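# The chiral Lagrangian and the Gell-Mann–Oakes–Renner relation in strongly coupled lattice gauge theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $U(N)$ lattice gauge theory with dynamical staggered quarks in dimensions $d\ge3$, at fixed large $N$ and fixed small inverse coupling $\beta$. The quark mass $m$ tends to zero after the infinite volume limit. We prove that the generating functional for slowly varying sources converges to the classical action of the leading-order chiral Lagrangian. Consequently the pion field responds to a source with a mass that obeys the Gell-Mann–Oakes–Renner relation $F^2m_\pi^2=m\Sigma$. At $\beta=0$ we also prove that the pion two-point function is asymptotic to the free propagator with this mass. The proof uses a finite-range renormalisation group with a contractive non-perturbative coordinate, extended to allow arbitrary configurations of mass insertions.

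## 1 Introduction and main results

### 1.1 Background

Pions are understood to be the Goldstone bosons of a chiral symmetry that is weakly broken by the quark mass $m$. The quantitative form of this statement is the relation $F^2m_\pi^2\sim m\Sigma$ of Gell-Mann, Oakes and Renner [GOR], where $F$ is the pion decay constant and $\Sigma$ the chiral condensate. More generally, chiral perturbation theory [We, GL] asserts that a gauge theory responds to slowly varying sources, at leading order, as a classical field theory whose only parameters are $F$ and $\Sigma$. The usual derivations assume that pion exchange dominates at long distances. To our knowledge, neither statement has been deduced rigorously from the functional integral of a gauge theory. We do so here for a strongly coupled lattice theory.

The closest earlier work is by Salmhofer and Seiler [SS]. At $\beta=0$ and for $d\ge4$, they proved chiral symmetry breaking for $U(1)$ and chiral long-range order for $U(N)$ with $N\le4$. Long-range order and Goldstone modes in four-fermion models are treated in [GK, FG]. These papers use reflection positivity and do not determine the dependence of the pion on the quark mass. Formal expansions for large $N$ or $d$ appear in [KS, KMP]. For classical spin systems, the massless phase is analysed in [BO, DW].

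Our main tool is the renormalisation group step of Brydges and Slade [BS], which descends from [BY]. All errors are stored in a coordinate $K$ indexed by polymers. A finite-range expectation preserves its factorisation, and a change of variables redistributes its relevant parts so that the remainder contracts. We combine this with the following earlier ideas.

1. The dimer representation is due to Rossi and Wolff [RW].
2. The integer constraint is handled by Poisson summation and complex translation as in [FS], within a preliminary integration as in [BPR]. Inserting an external field scale by scale is also done in [BPR].
3. The covariance decomposition is a variant of [Ba], the regulators are modelled on [ABKM], the form of the change of variables is close to [DH], and the tuning argument is that of [BSi].
4. The last step is a mean-field limit for a Coulomb gas, in the spirit of [Ke].

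Two difficulties require additions to the method. Vortex loops depend on the field throughout a spanning surface, so we let the radius of analyticity depend on the polymer. Also, the mass is a relevant perturbation. We expand in it to all orders and run the renormalisation group for each configuration of insertions.

### 1.2 The model

Let $\Lambda$ be a $d$-dimensional discrete torus of even side, and let $\varepsilon_x=(-1)^{x_1+\dots+x_d}$. Every edge $e=(x,y)$ is oriented from its even endpoint to its odd endpoint and carries a Haar distributed $U_e\in U(N)$. Each site carries Grassmann variables $\psi_x^i,\bar\psi_x^i$, $1\le i\le N$, with $\int\prod_i\bar\psi^i_x\psi^i_x=1$. Put
$$M_x=\bar\psi_x\psi_x,\qquad \pi_x=\varepsilon_xM_x,\qquad h_e=\tau_e\bar\psi_xU_e\psi_y,\qquad h_e'=-\tau_e\bar\psi_yU_e^*\psi_x .$$
The staggered signs $\tau_e=\pm1$ have product $-1$ around each plaquette. For masses $m_x\ge0$ and a real 1-form $a$, let
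$$Z(m,a)=\int dU\,d\psi\,\exp\Big(\beta\sum_p\operatorname{Re}\operatorname{tr}U_p+\sum_e(e^{a_e}h_e+h_e')+\sum_xm_xM_x\Big),$$
where $U_p$ is the holonomy of the plaquette $p$. Expectations are written $\langle\cdot\rangle$. Absorbing $\tau_e$ into $U_e$ only changes the sign of $\beta$, so we take $\tau_e=1$.

The chiral symmetry multiplies $\bar\psi$ on even sites and $\psi$ on odd sites by opposite phases. The field $a$ couples to its Noether current, and $\pi_x$ is the pion field.

Let $\alpha$ be a smooth 1-form on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Let $s_+,s_-$ be smooth functions on $\mathbb T^d$, either both strictly positive or both zero. For an even integer $T$ we use the sources
$$m_x=T^{-2}s_{\varepsilon_x}(x/T),\qquad a_{(x,y)}=\int_{x/T}^{y/T}\alpha ,\tag{1.1}$$
and we write $\mathcal V=|\Lambda|T^{-2}$. In all limits, the side of $\Lambda$ first tends to infinity through the factorials, and then $T\to\infty$. Thus $X\to X_0$ means $\lim_T\limsup_\Lambda|X-X_0|=0$, and $o(\cdot)$ refers to the same limit.

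### 1.3 Main results

**Theorem 1.1.** *Let $d\ge3$. For $N\ge N_0(d)$ there is $\beta_0(N,d)>0$ with the following property. For $|\beta|\le\beta_0$ there exist $F,\Sigma>0$ such that, for all sources (1.1),*
$$\frac1{\mathcal V}\log\frac{Z(m,a)}{Z(0,0)}\to\min_{\theta:\mathbb T^d\to\mathbb R}\int_{\mathbb T^d}\Big(\frac{F^2}2|\nabla\theta-\alpha|^2+\frac\Sigma2\big(s_+e^{\theta}+s_-e^{-\theta}\big)\Big).\tag{1.2}$$
*As $N\to\infty$, uniformly in $|\beta|\le\beta_0$,*
$$F^2\sim F_0^2=\frac{(2d-1)N}{4d(d-1)},\qquad\Sigma\sim\Sigma_0=\frac{N\sqrt{2d-1}}{2d}.$$

The integrand in (1.2) is, up to overall sign, the chiral Lagrangian at the imaginary Goldstone angle appropriate to real sources. The case $s_\pm=0$ identifies $F$ as the decay constant, defined through the response of the current in the massless theory.

For $s_\pm>0$ the minimiser is unique by convexity, and it is smooth by the maximum principle and elliptic regularity. The hypotheses of Theorem 1.1 remain in force below.

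**Corollary 1.2.** *Let $s_\pm>0$ and let $\theta$ be the minimiser. For smooth $f_\pm$,*
$$\frac1{|\Lambda|}\sum_xf_{\varepsilon_x}(x/T)\langle M_x\rangle\to\frac\Sigma2\int_{\mathbb T^d}\big(f_+e^\theta+f_-e^{-\theta}\big).$$

A constant mass and $\alpha=0$ give $\theta=0$, so $\Sigma$ is the condensate. For $s_\pm=s\mp j$ and $\alpha=0$, the mean pion field is $\Sigma\sinh\theta$, where
$$-F^2\nabla^2\theta+s\Sigma\sinh\theta=j\Sigma\cosh\theta .\tag{1.3}$$

**Theorem 1.3** (Gell-Mann–Oakes–Renner relation). *Fix $s>0$ and $p_0\in2\pi\mathbb Z^d\setminus\{0\}$. Let $a=0$, $m=s/T^2$, $p=p_0/T$ and*
$$m_\pi^2=m\Sigma/F^2 .$$

*(i) For $m_x=m(1-t\varepsilon_x\cos p\cdot x)$ with $|t|<1$, the quantity $2|\Lambda|^{-1}\sum_x\langle\pi_x\rangle\cos p\cdot x$ converges, and its limit is*
$$t\,\Sigma\,\frac{m_\pi^2}{|p|^2+m_\pi^2}+O(t^2).$$

*(ii) For $\beta=0$ and $m_x=m$, the truncated two-point function obeys*
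$$-\sum_x\langle\pi_0;\pi_x\rangle\cos p\cdot x=\frac{\Sigma^2}{F^2}\,\frac{1+o(1)}{|p|^2+m_\pi^2}.$$

The pion mass is thus identified as the pole of the limiting response. We do not prove a spectral gap at fixed $m$, and we exchange the limit with differentiation at $t=0$ only for $\beta=0$.

## 2 Reduction to a key theorem

### 2.1 Monomers and dimers

We expand $Z(m,a)=\sum_\nu Z_\nu(a)\prod_xm_x^{\nu_x}/\nu_x!$, and regard $\nu$ as a configuration of $|\nu|=\sum_x\nu_x$ *monomers* with charge $\rho_x=\varepsilon_x\nu_x$. Let $w(k)=(N-k)!/(N!\,k!)$.

We use the following form of the theorem of [KP]. Suppose that a hard-core polymer gas has real activities $y(X)$, and that for each $X$ the sum of $|y(X')|e^{|X'|}$ over $X'$ incompatible with $X$ is at most $|X|$. Then its partition function $\Xi$ is positive, and
$$|\log\Xi|\le\sum_X|y(X)|e^{|X|}.\tag{2.1}$$

**Lemma 2.1.** *There are real numbers $y(\gamma,k)$, indexed by connected edge sets $\gamma$ and $k\in\{0,\dots,N\}^\gamma$, invariant under automorphisms of $\Lambda$ and bounded by $(C_N|\beta|)^{|\gamma|/4}$, such that*
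$$Z_\nu(a)=(N!)^{|\Lambda|}\sum_k\Xi(k)\prod_ew(k_e)e^{a_ek_e},\qquad\Xi(k)=\sum_{\{\gamma_i\}}\prod_iy(\gamma_i,k).$$
*The first sum is over $k_e\in\{0,\dots,N\}$ with $\nu_x+\sum_{e\ni x}k_e=N$ for all $x$. The second is over vertex-disjoint families.*

The proof is in Appendix A. For small $\beta$ we have $\Xi>0$ by [KP]. Hence $Z_\nu\ge0$, and $\log Z$ is convex in $(\log m_x)$. Also $Z_\nu=0$ unless $\sum_x\rho_x=0$. The constraint gives, for every real function $\phi$,
$$Z(m,a)=e^{-N\sum_x\varepsilon_x\phi_x}Z(me^{\varepsilon\phi},a-\mathrm d\phi).\tag{2.2}$$

### 2.2 The key theorem

Distances are measured in the supremum norm. Given $R$, a monomer is *crowded* if another monomer lies within distance $R$, and otherwise it is *isolated*. Let $|\nu|_{\rm cr}$ be the number of crowded monomers.

**Theorem 2.2.** *There exist $F,\Sigma$ with the asymptotics of Theorem 1.1, and the following objects.*

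- *Numbers $R,\Theta\ge1$, depending on $T$, with $\Theta^{2^{d+1}}R^dT^{-2}\to0$.*
- *Functions $\Sigma_T(x)\in[\Sigma_0/2,2\Sigma_0]$, with an odd period at most $R$, whose mean tends to $\Sigma$.*
- *Constants $\mathcal C=\mathcal C(T,\Lambda)>0$.*

*For each $\alpha$, define $I_\nu$ by $Z_\nu(a)=\mathcal C\,e^{F^2\|a\|^2/2}\,I_\nu\prod_x\Sigma_T(x)^{\nu_x}$. Then the following bounds hold uniformly in $\nu$.*

*(i) For all $\nu$, $I_\nu\le\Theta^{|\nu|_{\rm cr}}e^{o(\mathcal V+|\nu|)}$.*

*(ii) Fix $S\ge2$, and take a $T$-periodic partition into boxes $\Omega$ with sides between $ST^{2/d}$ and $2ST^{2/d}$. Suppose that all monomers are isolated and that each box contains $O(S^d)$ of them. Suppose also that the box charges $\rho(\Omega)$ are $T$-periodic, sum to zero, and lie within $2$ of $-F^2T^{d-2}\int_{\Omega/T}\operatorname{div}\alpha$. Then $I_\nu\ge e^{-(O(S^{-2d})+o(1))\mathcal V}$.*

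### 2.3 Proof of main results

*Proof of Theorem 1.1.* Apply (2.2) with $\phi_x=\theta(x/T)$, where $\theta$ is a minimiser. Summation by parts shows that the alternating sum is $o(\mathcal V)$. We may therefore assume that $\theta=0$ is a minimiser, which means
$$-F^2\operatorname{div}\alpha=\tfrac12\Sigma(s_+-s_-).\tag{2.3}$$
We have $\|a\|^2/\mathcal V\to\int|\alpha|^2$. With $\mu_x=m_x\Sigma_T(x)$, we also have $\mathcal V^{-1}\sum_x\mu_x\to\frac\Sigma2\int(s_++s_-)$. It suffices to prove
$$\log\sum_\nu I_\nu\prod_x\frac{\mu_x^{\nu_x}}{\nu_x!}=\sum_x\mu_x+o(\mathcal V),\tag{2.4}$$
since the case of zero sources then gives $\log Z(0,0)=\log\mathcal C+o(\mathcal V)$.

For the upper bound we use Theorem 2.2(i). We must show that $\mathbb E\,\Theta^{|\nu|_{\rm cr}}=e^{o(\mathcal V)}$ for independent Poisson variables $\nu_x$ of mean $O(T^{-2})$. Cut each coordinate circle into an even number of intervals with lengths between $R$ and $2R$. Pairing consecutive intervals gives $2^d$ partitions of $\Lambda$ into cells. Every crowded monomer shares a cell with another monomer in one of these partitions.

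The number $n$ of monomers in a cell has mean $\bar\mu=O(R^dT^{-2})$. With $\Theta_1=\Theta^{2^d}$, we have $\mathbb E\,\Theta_1^{n1_{n\ge2}}\le1+(\Theta_1\bar\mu)^2$. Hölder's inequality now gives
$$\log\mathbb E\,\Theta^{|\nu|_{\rm cr}}=O(\Theta_1^2R^dT^{-2})\mathcal V=o(\mathcal V).$$

For the lower bound, take $\nu=0$ if $s_\pm=0$. Otherwise let $\mu_\Omega^\pm=\frac\Sigma2T^{d-2}\int_{\Omega/T}s_\pm$, which is of order $S^d$. By (2.3), the two signs have equal totals over a period. Choose periodic integers $n^\pm_\Omega$ within $1$ of $\mu^\pm_\Omega$, again with equal totals.

Place $n^\pm_\Omega$ monomers of each sign in $\Omega$, one at a time, keeping them isolated. This excludes a fraction $o(1)$ of the box at each placement, and Theorem 2.2(ii) applies to the result. The total of $\prod_x\mu_x^{\nu_x}$ over these configurations is at least
$$\prod_{\Omega,\pm}\frac{((1-o(1))\mu_\Omega^\pm)^{n_\Omega^\pm}}{n_\Omega^\pm!}\ge\exp\Big(\sum_x\mu_x-\big(O(S^{-d}\log S)+o(1)\big)\mathcal V\Big).$$
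Letting $S\to\infty$ proves (2.4). ∎

*Proof of Corollary 1.2.* Replace $s_\pm$ by $s_\pm e^{tf_\pm/s_\pm}$. The left side of (1.2) is convex in $t$, and hence so is its limit. The limit is bounded above by the integral evaluated at the fixed function $\theta$, with equality at $t=0$. It is therefore differentiable at $0$, with the same derivative as that integral. By convexity the derivatives at $0$ converge, which is the claim. ∎

*Proof of Theorem 1.3.* (i) Take $j=ts\cos p_0\cdot x$ in (1.3). The implicit function theorem gives
$$\theta=\frac{ts\Sigma}{F^2|p_0|^2+s\Sigma}\cos p_0\cdot x+O(t^2),$$
and Corollary 1.2 applies.

(ii) At $\beta=0$, Lemma 2.1 says that $Z(m,0)$ is obtained from $\prod_xm_x^N$ by applying $\sum_kw(k)(\partial_{m_x}\partial_{m_y})^k$ for each edge. Call a polynomial stable if it has no zero with all variables in the open right half-plane.

We use [BB, Theorem 1.1], with the half-plane rotated. It states that a linear operator on polynomials of degree at most $N$ in each variable maps stable polynomials to stable polynomials or to zero, provided its value on $\prod_x(m_x+m_x')^N$ is stable in $(m,m')$. The edge operator maps $X^NY^N$ to $(1+XY)^N$, so this condition holds. Hence $Z(m,0)$ is stable. Related statements appear in [HL, HPS].

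For the masses in (i), $\mathcal V^{-1}\log(Z/Z(0,0))$ is therefore holomorphic in $|t|<1$. Its real part is bounded above by its value at constant mass $2m$. By Theorem 1.1 and Vitali's theorem, its second derivative at $0$ converges to that of the limit. Thus (i) can be differentiated at $t=0$, and this gives (ii). ∎

## 3 Preliminaries to proof of Theorem 2.2

### 3.1 Structure of proof and parameters

Section 4 writes $Z_\nu$ as a Gaussian expectation of a polymer sum. Section 5 integrates out one scale. Section 6 iterates up to a scale $J$ at which the bulk remainder is negligible and the monomers are still dilute. Section 7 estimates what is left.

The parameters are chosen in the following order:

1. $\kappa<1$ and a large $h$, depending only on $d$;
2. a large odd integer $L$;
3. a large $A$;
4. a small $\delta$;
5. a large $N$, and then a small $\beta_0$.

Constants $C,c$ depend only on $d$. Constants $C_A$ may also depend on $L$ and $A$. Implicit constants in Sections 2 and 7 may depend on all these parameters and on the sources.

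Let $\ell_j=(100d+1)L^j$. Let $J$ be the largest integer with $\ell_J^{d+1/8}\le T^2$, and let $R=J^2\ell_J$. Then
$$L^{-J/4}|\Lambda|\ell_J^{-d}=o(\mathcal V),\qquad R^dT^{-2}\le J^{2d}\ell_J^{-1/8}.\tag{3.1}$$
We may assume that the side of $\Lambda$ is a large even multiple of $T\ell_J$.

### 3.2 Covariance decomposition

The Laplacian $\Delta=\mathrm d\mathrm d^*+\mathrm d^*\mathrm d$ acts componentwise on lattice forms, with spectrum in $[0,4d]$. Its inverse is defined to vanish on constants. Let $\mathsf P$ be the orthogonal projection onto the coexact 1-forms $\mathrm d^*\omega$. The symbol $\nabla^l$ ranges over products of $l$ forward differences.

For $\lambda=4d\sin^2t$, put $\chi_{-1}=1$ and, for $j\ge0$,
$$\chi_j(\lambda)=\Big(1-\frac\lambda{4d}\Big)\big(1-(1-\mathsf f_j)^2\big),\qquad\mathsf f_j=\Big(\frac{\sin L^jt}{L^j\sin t}\Big)^{6d}.$$
Then $\chi_j$ is a polynomial in $\lambda$ of degree at most $6dL^j$. It decreases with $j$, equals $1$ at $\lambda=0$, and obeys $0\le\chi_j\le C(1+\ell_j^2\lambda)^{-3d}$.

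Let $D_j=\chi_j-\chi_{j+1}$ for $-1\le j<J$, and let $D_J=\chi_J$. Put $\Gamma_j=D_j/\lambda$ and $\Gamma_<=\sum_{j<J}\Gamma_j$. We evaluate these functions at $\Delta$, with $\Gamma_J=0$ on constants. For $j<J$, $\Gamma_j$ is a polynomial and has range less than $\ell_{j+1}/10$. Also $\Gamma_{-1}=1/4d$, while $\Gamma_j$ annihilates constants for $j\ge0$.

Let $\omega_j$ be independent centred Gaussian 2-forms with covariances $\Gamma_j$, and let $\zeta_j=\mathrm d^*\omega_j$. Then $\zeta_j$ has covariance $\mathsf PD_j$, and $\sum_j\zeta_j$ has covariance $\mathsf P$. For $j\ge0$, $\omega_j$ has spatial mean zero. For $j\ge0$ and $l\le2d$, summation over momenta gives
$$\mathbb E|\nabla^l\zeta_j(x)|^2\le C\ell_j^{-d-2l},\qquad|\nabla^l\chi_j(x,y)|\le C\ell_j^{-d-l},\qquad|\Gamma_j(x,y)|\le C\ell_j^{2-d}.\tag{3.2}$$

### 3.3 Polymers

*Blocks* at scale $j$ are the cubes of side $\ell_j$ centred on $\ell_j\mathbb Z^d$. A *polymer* $X$ is a union of $|X|$ blocks. Blocks *touch* if their distance is at most $1$, and this defines connected components. A connected polymer is *small* if $|X|\le2^d$, and *large* otherwise. The smallest polymer at scale $j+1$ containing $X$ is $\overline X$. By [BS, Lemma C.3], there is $\eta_0(d)>1$ such that, for $L>2^d$,
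$$|X|\ge\eta_0|\overline X|\quad\text{for every large connected }X.\tag{3.3}$$

Let $X^+$ be the set of sites within distance $\ell_j/5$ of $X$. Let $\operatorname{diam}X$ be one plus the greatest distance between its sites. A connected $X$ is *giant* if $\operatorname{diam}X$ is at least a quarter of the side of $\Lambda$. We put $X^\square=\Lambda$ if $X$ is giant. Otherwise $X^\square$ is the smallest rectangular box containing $X^+$.

A block is *marked* if it touches or equals a block containing a monomer. Let $\mathsf X_j$ be the union of the marked blocks, and let $\mathsf X_j(x)$ be the union of the $3^d$ blocks marked by a monomer at $x$. We write $|X|'$ for the number of unmarked blocks in $X$, and $\nu(X)$ for the number of monomers in $X$.

A polymer is *admissible* if it contains every marked block that it touches. In that case $|X|\le|X|'+3^d\nu(X)$.

### 3.4 Regulators

Let $h_j=2^jh$, and let $\|\cdot\|_Y$ be the $\ell^2$ norm over sites in $Y$. Define
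$$|\phi|_{j,Y}=h_j^{-1}\max_{l\le d}\ell_j^{d/2+l}\sup_Y|\nabla^l\phi|,\qquad H_j(Y,\eta)=C_0h_j^{-2}\sum_{l\le2d}\ell_j^{2l}\|\nabla^l\eta\|_Y^2 .$$
By the Sobolev inequality on a cube, we can fix $C_0=C_0(d)$ so that
$$|\phi|_{j,Y}\le2L^{-d/2}|\phi|_{j+1,Y},\qquad\sum_{B\subset X}|\eta|^2_{j,B^+}\le H_j(X^+,\eta).\tag{3.4}$$

For a sequence $g=(g_k)_{k\ge-1}$ of real 1-forms, put
$$\mathcal H_j(Y;g,\eta)=\frac\kappa2\Big\|\eta+\sum_{k=-1}^{j-1}g_k\Big\|_Y^2+\sum_{i=1}^jH_i\Big(Y,\eta+\sum_{k=i}^{j-1}g_k\Big),$$
$$G_j(Y;g,\eta)=\sup_{(\xi_k)}\Big\{\mathcal H_j\big(Y;(g_k+D_k^{1/2}\xi_k)_k,\eta\big)-\frac12\sum_{k<j}\|\xi_k\|^2\Big\},$$
$$G_j'(Y;g,\eta)=\sup_\xi\Big\{G_j(Y;g,\eta+D_j^{1/2}\xi)-\frac12\|\xi\|^2\Big\}.$$
The suprema are over coexact forms. With the last term omitted when $j=-1$,
$$G_{j+1}(Y;g,\eta)=G_j'(Y;g,\eta+g_j)+H_{j+1}(Y,\eta).\tag{3.5}$$
Let $\kappa'=(1+\kappa)/2$, and fix $\epsilon>0$ with $\kappa''=(1+\epsilon)\kappa'<1$.

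**Lemma 3.1.** *Let $h$ be large, let $-1\le j\le J$, and let $X$ be a polymer at scale $\max(j,0)$.*

*(i) $G_j(Y;g,\eta)$ is a nonnegative quadratic form in $(g,\eta)$, increasing in $Y$, and $G_j\le C\mathcal H_j$. Moreover $G_j(X^+;\cdot)$ is additive over the components of $X$.*

*(ii) If $g_k=\mathrm d\Gamma_k\rho'$ for $k<j$, then for every 1-form $\xi$,*
$$G_j(Y;g,\chi_j^{1/2}\xi)\le\frac{\kappa'}2\Big(\|\xi\|^2+\sum_{k<j}(\rho',\Gamma_k\rho')\Big).$$

*(iii) $\mathbb Ee^{G_j(X^+;g,\eta+\zeta_j)}\le C^{|X|}e^{G_j'(X^+;g,\eta)}$ and $\mathbb Ee^{(1+\epsilon)G_j(X^+;0,\zeta_j)}\le C^{|X|}$.*

*Proof.* We have $\chi_j+\sum_{k=i}^{j-1}D_k=\chi_i$, and $(\ell_i^2\lambda)^l\chi_i\le C$ for $l\le2d$. For arbitrary 1-forms $\xi_k$, the Cauchy–Schwarz inequality in momentum space therefore gives
$$\mathcal H_j\big(Y;(D_k^{1/2}\xi_k)_k,\chi_j^{1/2}\xi_j\big)\le\Big(\frac\kappa2+\frac C{h^2}\Big)\sum_{k\le j}\|\xi_k\|^2\le\frac{\kappa'}2\sum_{k\le j}\|\xi_k\|^2 .\tag{3.6}$$
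Every nonnegative quadratic form obeys $q(u+u')\le q(u)/\kappa'+Cq(u')$, so (3.6) gives $G_j\le C\mathcal H_j$. This proves (i), except for additivity.

For (ii), write $g_k=D_k^{1/2}\xi_k'$ with $\xi_k'$ exact and $\|\xi_k'\|^2\le(\rho',\Gamma_k\rho')$. Exact and coexact forms are orthogonal, so (3.6) gives the claim.

By (ii), on coexact forms $G_j(Y;0,D_j^{1/2}\xi)=\frac12(\xi,\mathsf T\xi)$ with $0\le\mathsf T\le\kappa'$. Gaussian integration gives
$$\mathbb Ee^{G_j(Y;g,\eta+\zeta_j)}=\det(1-\mathsf T)^{-1/2}e^{G_j'(Y;g,\eta)}.\tag{3.7}$$
For $Y=X^+$, the logarithm of the prefactor is at most $C\operatorname{tr}\mathsf T\le C\,\mathbb E\mathcal H_j(X^+;0,\zeta_j)\le C|X|$, by (3.2). The same argument applies to $(1+\epsilon)\mathsf T$. This proves (iii).

Finally, the sets $X_i^+$ for distinct components are farther apart than the ranges of all $\zeta_k$ with $k<j$. Additivity follows by induction from (3.5), (3.7) and independence. ∎

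### 3.5 Activities and norms

An *activity* at scale $j$ is a function $K(X,\eta)$ of an admissible connected polymer and a real 1-form, with three properties.

- It depends only on $\eta$ in $X^\square$.
- $K(X,\eta+\mathrm d^*\omega)=K(X,\eta)$ whenever $\omega$ has mean zero and vanishes on $X^+$.
- It extends holomorphically to the fields $\eta+u$, where $u$ is complex and $|u|_{j,X^\square}<\ell_j/\operatorname{diam}X$.

We extend $K$ multiplicatively over components, with $K(\varnothing)=1$. From now on $g_k=F^{-1}\mathrm d\Gamma_k\rho$ for $k<J$. With the supremum over $\eta,u$ as above, put
$$\|K\|_X=A^{|X|'}\sup|K(X,\eta+u)|\,e^{-G_j(X^+;g,\eta)},\qquad\mathcal Z^\nu(K;\eta)=\sum_{X\supset\mathsf X_j}K(X,\eta).$$

The case with no marks and $g=0$ is called the *bulk* case. There we write $\mathcal Z$ for the polymer sum, and $\|K\|=\sup_X\|K\|_X$.

An automorphism $E$ acts on 1-forms by $(E\eta)_{Ee}=\eta_e$, with both edges oriented from even to odd. In particular, an odd translation acts as minus the usual translation. A bulk activity is *symmetric* if $K(EX,E\eta)=K(X,\eta)$ for all non-giant $X$ and all $E$ that preserve the paving by blocks.

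Let $Q(B,\eta)=\frac12\sum_{x\in B}\sum_{e\ni x}\eta_e^2$ for a block $B$, and let $Q$ vanish on other connected polymers. The activity $Q_j=A^{-1}h_j^{-2}Q$ is symmetric, and $\|Q_j\|\le C$.

## 4 The initial coordinate

Let $k_0=N/2d$, so that $\Sigma_0^2=k_0(N-k_0)$ and $F_0^2=\Sigma_0^2/(N-2k_0)$. Using the Gamma function to define $w(k_0)$, put
$$v(k)=\Sigma_0^{2(k-k_0)}w(k)/w(k_0),$$
with $v=0$ at integers outside $[0,N]$. Let $F^2=(1+t)F_0^2$, where $|t|\le t_0=2\delta/(Ah^2)$. The value of $t$ is chosen in Section 6. We write $\epsilon_N$ for quantities that tend to zero as $N\to\infty$.

**Lemma 4.1.** *There are $\kappa_1(d)<1$ and a real extension of $v$ from $\mathbb Z$ to $\mathbb R$ with the following property. For any fixed $h_*$ and large $N$,*
$$v(k_0+Fs)=e^{-(1+t)s^2/2}(1+f(s)),\qquad|f(s)|\le\epsilon_Ne^{\kappa_1(\operatorname{Re}s)^2/2},$$
*with $f$ holomorphic for $|\operatorname{Im}s|\le h_*$. If $\beta_0$ is small, the functions $y(\gamma,\cdot)$ have real, invariant extensions that are holomorphic and bounded by $\epsilon_N^{|\gamma|}$ in the corresponding strips.*

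The proof is in Appendix B. We fix $\kappa\in(\kappa_1,1)$.

Let $n^0$ be the 1-form with $n^0_e=k_0$, and let $\tilde\rho=\rho/F-F\mathrm d^*a$. Let $\vartheta$ be uniformly distributed on $(\mathbb R/2\pi\mathbb Z)^{d(d-1)/2}$.

**Proposition 4.2.** *Suppose that $\sum_x\rho_x=0$. Then*
$$Z_\nu(a)=\mathcal C_0\,\Sigma_0^{|\nu|}e^{(a,n^0)+\frac12F^2\|a\|^2-\frac12(\tilde\rho,\Delta^{-1}\tilde\rho)}\sum_be^{-\frac12\|b\|^2}\,\mathbb E\int d\vartheta\,\mathcal Z\Big(K_0;Fa+\mathrm d\Delta^{-1}\tilde\rho+b+\sum_{j=0}^J\zeta_j\Big).\tag{4.1}$$
*Here $b$ runs over the constant 1-forms in a translate of $F^{-1}|\Lambda|^{1/d-1}\mathbb Z^d$, and $\mathcal C_0>0$ is independent of $\nu$ and $a$. The $\vartheta$-integral is nonnegative for every value of the $\zeta_j$.*

*The bulk activity $K_0$ is real. On non-giant polymers it is symmetric, pointwise continuous in $t$, and independent of $\nu,a,b,\vartheta,\Lambda$. Uniformly in these parameters,*
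$$\|K_0+\tfrac12tQ\|\le C_A(t^2+\epsilon_N).\tag{4.2}$$

*Proof. Poisson summation.* Put $n=k-n^0$. The constraint in Lemma 2.1 becomes $\mathrm d^*n=\rho$. Since $\sum_ek_e=(N|\Lambda|-|\nu|)/2$, replacing $w$ by $v$ produces $\Sigma_0^{|\nu|}$ and a constant. Let
$$\Phi(\eta)=e^{-t\|\eta\|^2/2}\,\Xi(n^0+F\eta)\prod_e(1+f(\eta_e)).$$
The weight of $n$ is then $e^{(a,n^0)+F^2\|a\|^2/2}\Phi(n/F)e^{-\|n/F-Fa\|^2/2}$.

An integer cycle on the torus with no winding is an integer boundary. The allowed $n$ therefore split into cosets $n_*+\mathcal L$, where $\mathcal L$ is the image of the integer 2-forms under $\mathrm d^*$. We label a coset by the constant part $b$ of $n/F-Fa$. The exact part of $n/F-Fa$ is $\mathrm d\Delta^{-1}\tilde\rho$, and the Gaussian weight of its coexact part is proportional to the density of $\sum_{j\ge-1}\zeta_j$.

This gives (4.1), with the $\vartheta$-integral at the field $\eta$ replaced by
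$$\sum_{n\in n_*+\mathcal L}\Phi(n/F)\,\mathsf p(n/F-\eta)\ge0,$$
where $\mathsf p$ is the density of $\zeta_{-1}$ on coexact forms. By Lemma 4.1 the summand is a Schwartz function. The lattice dual to $\mathcal L$ consists of the forms $\mathrm d^*\Delta^{-1}q$, with $q$ a closed integer 2-form of mean zero. Hence the sum is a constant multiple of
$$\sum_qe_q(\eta)\,\mathbb E\big[e^{2\pi iF(q,\omega_{-1})}\Phi(\eta+\zeta_{-1})\big],\qquad e_q(\eta)=e^{2\pi i(\mathrm d^*\Delta^{-1}q,\,F\eta-n_*)}.\tag{4.3}$$
We remove the condition on the mean of $q$ by inserting $\int d\vartheta\,e^{i\vartheta\cdot\sum_xq(x)}$.

*Polymer expansion.* Up to a constant, $e^{-t\|\eta\|^2/2}=\prod_B(1+p_B)$, where $p_B=e^{-t(Q(B,\eta)-\mathbb EQ(B,\zeta_{-1}))/2}-1$. Expand this product, the product over edges, and $\Xi$. For each resulting term of (4.3), let $X$ consist of the selected blocks together with the blocks that meet a selected edge, a selected $\gamma$, or a plaquette in the support of $q$.

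The restriction of $q$ to each component of $X$ is closed. The entries of $\omega_{-1}$ are independent, so the sum factorises over components. This defines $K_0$.

We modify the definition off the affine space $Fη\in n_*+\operatorname{ran}\mathsf P$. If $X$ is connected and non-giant, then $q$ is dual to a cycle of dimension $d-2\ge1$ in a box. Sweeping this cycle to a point along the coordinate directions gives an integer 1-form $\mathfrak s$ with
$$\mathrm d\mathfrak s=q,\qquad\|\mathfrak s\|_1\le C\|q\|_1\operatorname{diam}X,$$
supported within distance $2$ of the bounding box of $q$. We replace $e_q(\eta)$ by the average of $e^{2\pi i(\mathfrak s,F\eta+n^0)}$ over the solutions with this support and least $\ell^1$ norm. On the affine space this changes nothing, because $n_*+n^0$ is integer valued.

For giant $X$ we keep $e_q$. There $\|\mathrm d^*\Delta^{-1}q\|_1\le C\|q\|_1\operatorname{diam}X$, by the standard bound $|\nabla\Delta^{-1}(0,x)|\le C(1+|x|)^{1-d}$.

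In both cases $e_q(\eta+\mathrm d^*\omega)=e_q(\eta)e^{2\pi iF(q,\omega)}$ for $\omega$ of mean zero. The two locality properties follow. Symmetry, continuity and independence of the parameters follow from the construction, and reality follows from $q\mapsto-q$.

*Estimate.* For $u$ in the domain of the norm, $|e_q(\eta+u)|\le e^{2\pi FC_1\|q\|_1}$ with $C_1=C_1(d)$. Translate each entry of $\omega_{-1}$ by $i(C_1+1)\operatorname{sgn}q_p$. The arguments of $f$ and $y$ stay in a strip whose width $h_*$ depends only on $d$. After summation over $q_p\ne0$, each plaquette in the support of $q$ contributes at most $Ce^{-2\pi F}$.

At most $C^{|X|}$ terms remain. Consider one with $i$ selected blocks and $i'$ edges or plaquettes, so that $i+4i'\ge|X|$. Since $\kappa_1<\kappa$, Lemma 3.1(iii) bounds it by
$$C^{|X|}|t|^i\epsilon_N^{i'}\,\mathbb Ee^{\kappa\|\eta+\zeta_{-1}\|^2_{X^+}/2}\le C^{|X|}|t|^i\epsilon_N^{i'}e^{G_0(X^+;0,\eta)}.$$
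Terms with $i'\ge1$ or $i\ge2$ therefore contribute at most $C_A(t^2+\epsilon_N^{1/2})$ to the norm. The remaining term is $\mathbb Ep_B(\eta+\zeta_{-1})$, which equals $-tQ/2$ up to an error of norm $C_At^2$. ∎

## 5 The renormalisation group step

### 5.1 Expectation and change of scale

Fix $0\le j<J$. For each small set $Y$ at scale $j+1$, let $V(Y,\cdot)$ be a polynomial in the field within distance $\ell_{j+1}/6$ of $Y$. Let $\|V\|$ be the supremum of $|V(Y,\phi)|/(1+|\phi|_{j+1,Y^+})^2$ over $Y$ and complex $\phi$. For admissible $U$ at scale $j+1$, define
$$K_+(U,\eta)=\sum_{X,\mathcal Y}\mathbb EK(X,\eta+g_j+\zeta_j)\prod_{Y\in\mathcal Y}\big(e^{-V(Y,\eta)}-1\big).\tag{5.1}$$
The sum is over scale-$j$ polymers $X\supset\mathsf X_j\cap U$ and families $\mathcal Y$ of distinct small sets, subject to
$$\overline X\cup\bigcup_{Y\in\mathcal Y}Y\cup(\mathsf X_{j+1}\cap U)=U.$$

By locality and the finite range of $\omega_j$, $K_+$ factorises over components and has the two locality properties. Expansion of $\prod_Ye^{-V(Y)}$ gives
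$$\mathbb E\mathcal Z^\nu(K;\eta+g_j+\zeta_j)=e^{\sum_YV(Y,\eta)}\mathcal Z^\nu(K_+;\eta).\tag{5.2}$$
We will choose $V$ so that $\sum_YV(Y,\eta)$ is constant. It then plays the role of the change of variables of [BS].

**Lemma 5.1.** *There exist $\Theta_0=\Theta_0(d)$ and $r=r(L,A)>0$ such that the following hold for admissible connected $U$.*

*(i) Let $\|V\|\le r$ and $\Theta'>0$. Suppose that for admissible connected $X\subset U$ we have $\|K\|_X\le r$ if $\nu(X)=0$, and $\|K\|_X\le\Theta'^{\,\nu(X)}$ otherwise. Then $\|K_+\|_U\le(\Theta_0\Theta')^{\nu(U)}$.*

*(ii) Consider the terms of (5.1) with $\mathcal Y=\varnothing$ and $X$ connected, where $X$ either is large with no monomer, or has both a monomer and an unmarked block. Their sum has norm at most $\Theta_0^{\nu(U)}L^{-d}\sup_X\|K\|_X$, the supremum being over these $X$.*

*Proof.* If $u$ is in the domain for $U$, and $X\subset U$ is connected, then (3.4) gives
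$$|u|_{j,X^\square}<2L^{1-d/2}\ell_j/\operatorname{diam}X.$$
Since $d\ge3$, $u$ is in the domain for $X$.

Let $n(X)$ be the number of small components of $X$ without monomers. By Lemma 3.1 and (3.5), the expectation in (5.1), evaluated at $\eta+u$, is at most
$$\Theta'^{\,\nu(U)}r^{n(X)}A^{-|X|'}C^{|X|}e^{G_{j+1}(U^+;g,\eta)-H_{j+1}(U^+,\eta)}.$$

Consider a component of $X\setminus\mathsf X_j$. If it is large, (3.3) applies. If it is small and touches $\mathsf X_j$, it lies in $\mathsf X_{j+1}$. Otherwise it is counted by $n(X)$. Hence $|\overline X|'\le|X|'/\eta_0+2^dn(X)$. For $A$ large and $r\le(8A)^{-2^d}$, this gives
$$r^{n(X)}(C/A)^{|X|'}\le(8A)^{-|\overline X|'}L^{-2d|X|'}.\tag{5.3}$$

Let $1/c_1$ be the number of small sets containing a given block. For small $r$, each factor indexed by $Y$ is at most $c_1(8A)^{-|Y|}\exp(c_1|\eta|^2_{j+1,Y^+})$. By (3.4), the product of these exponentials is at most $e^{H_{j+1}(U^+,\eta)}$.

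The powers of $8A$ combine to at most $(8A)^{-|U|'}$. Each of $\sum_XL^{-d|X|'}$ and $\sum_{\mathcal Y}c_1^{|\mathcal Y|}$ is at most $e^{|U|}$. Since $e^2<8$, and each of $X$ and $U$ has at most $3^d\nu(U)$ marked blocks, (i) follows. Holomorphy follows by dominated convergence.

In (ii) we have $n(X)=0$ and $|X|'\ge1$, so (5.3) has a spare factor $L^{-d}$. ∎

### 5.2 Contraction

Let $\mathrm{Tay}_k(X,\phi)$ be the term of degree $k$ in the Taylor series of $K^\sharp(X,\phi)=\mathbb EK(X,\phi+g_j+\zeta_j)$ at $\phi=0$.

**Lemma 5.2.** *Let $X$ be admissible and connected, with $\operatorname{diam}X\le2^d\ell_j$ and $G_j'(X^+;g,g_j)\le C$. Let $k\le2$. Then*
$$|\mathrm{Tay}_k(X,\phi)|\le C\|K\|_XA^{-|X|'}|\phi|_{j,X^\square}^k .$$
*If $U\supset X$ is admissible and connected at scale $j+1$, with $|U|'\le|X|'$, then the Taylor remainder after degree $k$ has norm at most $CL^{-(k+1)d/2}\|K\|_X$ on $U$.*

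*Proof.* The first bound is the Cauchy estimate, together with Lemma 3.1(iii).

For the second, let $\phi=\eta+u$ with $u$ in the domain for $U$. The function $s\mapsto K^\sharp(X,s\phi)$ is holomorphic within distance $2^{-d-1}/|\phi|_{j,X^\square}$ of $[0,1]$. By convexity of $G_j'$, it is bounded there by $C\|K\|_XA^{-|X|'}e^{G_j'(X^+;g,\eta+g_j)}$.

The Cauchy estimate bounds the remainder by $C|\phi|^{k+1}_{j,X^\square}$ times this quantity. Since $X^\square\subset U^+$, (3.4) gives $|\phi|^{k+1}_{j,X^\square}\le CL^{-(k+1)d/2}e^{H_{j+1}(U^+,\eta)}$. Now apply (3.5). ∎

**Proposition 5.3.** *In the bulk case there are linear maps $K\mapsto V$ and $K\mapsto\sigma(K)\in\mathbb R$, defined for real symmetric $K$ and depending only on its values on small sets, with the following properties.*

*The sum $\sum_YV(Y,\eta)$ is constant, $\|V\|\le C_A\|K\|$, $|\sigma(K)|\le C\|K\|$ and $\sigma(Q_j)=1$. The activity $K_+$ is real and symmetric. If $\|K\|$ is small, depending on $L$ and $A$, then*
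$$\|K_+-4\sigma(K)Q_{j+1}\|\le CL^{-1}\|K\|+C_A\|K\|^2 .\tag{5.4}$$

*Proof.* Let $B_z$ be the block with centre $\ell_jz$, and put
$$P_k(z)=\sum_{X\supset B_z,\ X\text{ small}}|X|^{-1}\mathrm{Tay}_k(X).$$
On constant fields, $P_2(0)$ is a quadratic form invariant under the symmetries of the cube. It is therefore a multiple of $Q_j(B_0)$, and we call the multiple $\sigma(K)$. By translation symmetry the multiple is the same for all $z$.

Let $\varpi$ be a smooth function with cubic symmetry, supported in $[-0.6,0.6]^d$, whose integer translates sum to $1$. For the block $B$ with centre $\ell_{j+1}z'$, put
$$W(B)=\sum_{B_z\subset B}P_2(z)+\sum_z\varpi(z/L-z')P_1(z),$$
and let $W$ vanish on other polymers. Define
$$V(Y)=\sum_{X\text{ small},\ \overline X=Y}\ \sum_{k=0}^2\mathrm{Tay}_k(X)-W(Y).$$
The terms of degrees $1$ and $2$ cancel in $\sum_YV(Y)$. All assertions except (5.4) now follow from the construction and Lemma 5.2.

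The map $(K,V)\mapsto K_+$ is holomorphic on complex lines and vanishes at $0$. By Lemma 5.1(i) it is bounded by $1$ on the ball of radius $r$. It therefore differs by at most $C_A\|K\|^2$ from its linear part
$$\sum_{X\text{ connected},\ \overline X=U}K^\sharp(X)-V(U).$$
Large sets contribute at most $L^{-d}\|K\|$, by Lemma 5.1(ii). The $O(L^d)$ small sets leave Taylor remainders of total norm at most $CL^{-d/2}\|K\|$. It remains to compare $W(B)$ with $4\sigma(K)Q_{j+1}(B)=\sigma(K)\sum_{B_z\subset B}Q_j(B_z)$.

The quadratic form $P_2(z)-\sigma(K)Q_j(B_z)$ vanishes on constants. It is bounded by $CA^{-1}\|K\||\phi|^2_{j,Y_z}$, where $Y_z$ is a cube of side $C\ell_j$ around $B_z$. On $Y_z$, the field $\phi$ differs from a constant by a field of scale-$j$ norm at most $CL^{-d/2-1}|\phi|_{j+1,B^+}$. By polarisation, each of these $L^d$ forms has norm at most $CL^{-d-1}\|K\|$ at scale $j+1$.

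Since $\ell_j$ is odd, symmetry shows that the linear part of $W(B)$ is $P_1(0)$ evaluated at
$$\tilde\phi=\sum_z(-1)^{z_1+\dots+z_d}\varpi(z/L-z')\,\phi(\cdot+\ell_jz).$$
To estimate $\nabla^l\tilde\phi$ on $Y_0$, sum by parts $d-l$ times in $z_1$. Each of the $O(L^d)$ resulting terms is at most $Ch_{j+1}\ell_{j+1}^{-d/2-l}L^{l-d}|\phi|_{j+1,B^+}$. Hence $|\tilde\phi|_{j,Y_0}\le CL^{-d/2}|\phi|_{j+1,B^+}$, and the linear part has norm at most $CL^{-d/2}\|K\|$. ∎

## 6 Flow of the non-perturbative coordinate

### 6.1 Bulk flow and choice of $F$

Starting from $K_0$, we define $V_j$ and $K_{j+1}$ by Proposition 5.3. On non-giant polymers these objects are independent of $\nu,a,b,\vartheta,\Lambda,T$, by induction.

**Proposition 6.1.** *There is $t\in[-t_0,t_0]$, independent of $\nu,a,b,\vartheta,\Lambda,T$, such that $\|K_j\|\le C_2\delta L^{-j/2}$ for all $j\le J$, with $C_2=C_2(d)$.*

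*Proof.* Let $\delta_j=\delta L^{-j/2}$, $\sigma_0=-tAh^2/2$ and $\sigma_{j+1}=4\sigma(K_j)$. Fix $c$ so that $\|K\|\le c$ implies $|\sigma(K)|\le\frac12$. We construct nested closed intervals $\mathcal I_j$ of values of $t$ such that $\sigma_j(\mathcal I_j)=[-\delta_j,\delta_j]$, and $\|K_j-\sigma_jQ_j\|\le c\delta_j$ on $\mathcal I_j$.

By (4.2) we can take $\mathcal I_0=[-t_0,t_0]$, if $\delta$ is small and then $N$ is large. On $\mathcal I_j$ we have $\|K_j\|\le C_2\delta_j$, so (5.4) gives
$$\|K_{j+1}-\sigma_{j+1}Q_{j+1}\|\le CL^{-1}\delta_j\le c\delta_{j+1}.$$
Also $|\sigma_{j+1}-4\sigma_j|\le2\delta_j$, and $\sigma_{j+1}$ is continuous in $t$ by dominated convergence. Its range on $\mathcal I_j$ therefore contains $[-2\delta_j,2\delta_j]$, and we can choose $\mathcal I_{j+1}$.

The choice uses only the functions $\sigma_j$, which are determined by small sets. Any $t\in\bigcap_j\mathcal I_j$ has the required property. ∎

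This fixes $F$.

### 6.2 Flow with monomers

Define $K_0^\nu(U,\eta)$ as the sum of $K_0(X,\eta+g_{-1})$ over $X$ with $X\cup(\mathsf X_0\cap U)=U$. Then $\mathcal Z^\nu(K_0^\nu;\eta)=\mathcal Z(K_0;\eta+g_{-1})$. Define $K^\nu_{j+1}$ from $K^\nu_j$ by (5.1), using the bulk polynomials $V_j$. We may assume that $\Theta_0\ge2^{3^d}$.

**Proposition 6.2.** *For $j\le J$ and admissible connected $X$, the following hold.*

*(i) If $\nu(X)=0$, then $\|K^\nu_j\|_X\le2C_2\delta L^{-j/2}$.*

*(ii) In general, $\|K^\nu_j\|_X\le\Theta_0^{(j+1)\nu(X)}$.*

*(iii) If $X$ contains exactly one monomer, at $x$, and it is isolated, then*
$$K^\nu_j(X)=z_j(x)1_{X=\mathsf X_j(x)}+\hat K_j(X),\qquad\|\hat K_j\|_X\le C_A\delta L^{-j/2}.$$
*The real number $z_j(x)$ does not depend on the other monomers or on $a,b,\vartheta,\Lambda,T$. It has period $\ell_j$ in $x$, and $z_0=1$, $|z_{j+1}-z_j|\le C_A\delta L^{-j/2}$.*

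*Proof.* All three statements hold for $j=0$, and we proceed by induction. Recall that $g_j$ is supported within distance $\ell_{j+1}/10+1$ of the monomers.

(i) A first induction shows that $K^\nu_j(X)=K_j(X)$ if $X^\square$ is farther than $\ell_j/2$ from all monomers. Now let $U$ be admissible and connected at scale $j+1$, with $\nu(U)=0$. It is farther than $2\ell_{j+1}$ from all monomers, so the regulators on its subsets do not involve $g$.

Thus $K^\nu_{j+1}(U)$ is the bulk map, with polynomials $V_j$, applied to $K_j^\nu(\cdot+g_j)$. This input agrees with $K_j$ on the small subsets of $U$. By Lemma 5.1(ii) and the quadratic remainder estimate,
$$\|K^\nu_{j+1}-K_{j+1}\|_U\le(L^{-d}+C_A\delta)\,3C_2\delta L^{-j/2}.$$
This advances (i).

(ii) This follows from (i) and Lemma 5.1(i).

(iii) For $\nu(U)=1$, the expression (5.1) is linear in the activity of the component containing $x$. It is holomorphic in $V_j$ and in the activities of the other components, all of which have norm at most $C_A\delta L^{-j/2}$. By Lemma 5.1(i) and the Schwarz lemma, the terms that involve any of these have total norm at most $C_A\delta L^{-j/2}$.

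In the remaining terms, $\mathcal Y=\varnothing$ and $X$ is connected. Those with $X\ne\mathsf X_j(x)$ contribute at most $CL^{-d}\sup\|\hat K_j\|_X$, by Lemma 5.1(ii).

The term $X=\mathsf X_j(x)$ contributes only to $U=\mathsf X_{j+1}(x)$. We define $z_{j+1}(x)$ as its value at $\eta=0$. Only the monomer at $x$ affects $g$ near $X$, so Lemma 3.1(ii) and (3.2) give the hypothesis of Lemma 5.2. That lemma, with $k=0$, yields $|z_{j+1}-z_j|\le C\sup\|\hat K_j\|_X$ and
$$\sup\|\hat K_{j+1}\|_U\le CL^{-d/2}\sup\|\hat K_j\|_X+C_A\delta L^{-j/2}.$$
This advances the bounds. The independence of $z_j$ from the other data follows from locality, and its periodicity follows from symmetry. ∎

## 7 Completion of proof of Theorem 2.2

Put
$$\Sigma_T(x)=\Sigma_0z_J(x)e^{-\Gamma_<(0,0)/2F^2},\qquad\Theta=C_3\Theta_0^{J+1},$$
with $C_3=C_3(d)$ large. By Proposition 6.2(iii) and (3.2), the mean of $\Sigma_T$ converges to a number $\Sigma$ with $|\Sigma/\Sigma_0-1|\le C_A\delta+C/N$. Since $\delta$ may tend to zero as $N\to\infty$, the asymptotics of $F$ and $\Sigma$ follow. Since $\Theta_0$ does not depend on $L$, (3.1) gives $\Theta^{2^{d+1}}R^dT^{-2}\to0$ for large $L$.

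We apply (5.2) $J$ times in (4.1). The constant $\mathcal C$ is $\mathcal C_0$ times the exponentials of the constants $\sum_YV_j(Y)$. The polymer sum becomes $\mathcal Z^\nu(K_J^\nu;\eta_*+\zeta_J)$, where
$$\eta_*=Fa'+\mathrm d\Gamma_J\tilde\rho+b,\qquad a'=a-\mathrm d\Gamma_<\mathrm d^*a .$$

The kernel of $\Gamma_<$ has $\ell^1$ norm $O(\ell_J^2)=o(T^2)$, so $\nabla^la'=O(T^{-1-l})$. Summation by parts gives $(a,n^0)=o(\mathcal V)$. Split $\rho$ and $g$ into crowded and isolated parts, and let
$$\mathcal E=(\tilde\rho,\Gamma_J\tilde\rho)+F^{-2}(\rho^{\rm cr},\Gamma_<\rho^{\rm cr})\ge0.$$
Since the range of $\Gamma_<$ is less than $R$,
$$(\tilde\rho,\Delta^{-1}\tilde\rho)=\mathcal E+F^{-2}\Gamma_<(0,0)(|\nu|-|\nu|_{\rm cr})+o(\mathcal V+|\nu|).\tag{7.1}$$
At most one isolated monomer lies near any block, and $\ell_J^dT^{-2}\to0$. Lemma 3.1(i,ii) therefore gives
$$G_J(X^+;g^{\rm iso},Fa')\le C|X|.\tag{7.2}$$

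Next we factor out $z_J(x)$ for each isolated monomer:
$$\mathcal Z^\nu(K^\nu_J;\eta)=\prod_{x\text{ isolated}}z_J(x)\ \sum_{\{X_i\}}\prod_i\mathsf k(X_i,\eta).\tag{7.3}$$
The sum is over families of mutually non-touching admissible connected polymers that cover all crowded monomers. The activity $\mathsf k(X)$ is $K^\nu_J(X)$ divided by the factors $z_J$ of its isolated monomers, with $1$ subtracted if $X=\mathsf X_J(x)$ for an isolated $x$.

Let $i(X)$ be the number of isolated monomers in $X$, except that $i(X)=1$ when $\nu(X)=0$. Then
$$|\mathsf k(X,\eta)|\le L^{-Ji(X)/2}\,\Theta_0^{(J+1)\nu^{\rm cr}(X)}(2/A)^{|X|'}e^{G_J(X^+;g,\eta)}.\tag{7.4}$$
For $\nu(X)\le1$ this follows directly from Proposition 6.2. For $\nu(X)\ge2$, connectedness forces at least $J^2/4$ unmarked blocks of $X$ to lie within distance $R/2$ of each isolated monomer in $X$. Then (7.4) follows from Proposition 6.2(ii), because $2\Theta_0^{J+1}2^{-J^2/4}\le L^{-J/2}$ for large $J$.

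*Proof of Theorem 2.2(i).* Let $X=\bigcup_iX_i$ and let $\xi$ be coexact. Exact, coexact and constant forms are mutually orthogonal. Hence (7.2) and Lemma 3.1(i,ii) give
$$G_J(X^+;g,\eta_*+\chi_J^{1/2}\xi)\le(1+\epsilon)G_J(X^+;g^{\rm cr},\eta_*-Fa'+\chi_J^{1/2}\xi)+C|X|\le\frac{\kappa''}2\big(\mathcal E+\|b\|^2+\|\xi\|^2\big)+C|X| .$$
By Lemma 3.1(iii), the product of the regulators in (7.4) has expectation at most $C^{|X|}e^{\kappa''(\mathcal E+\|b\|^2)/2}$. The factor involving $\mathcal E$ is cancelled by (7.1). The remaining sum over $b$ grows at most polynomially in $|\Lambda|$, so it is $e^{o(\mathcal V)}$.

A family $\{X_i\}$ is determined by the set $\mathcal M$ of isolated monomers that it covers and by the union $X'$ of its unmarked blocks. Each component of $X'$ either touches a block marked by $\mathcal M$ or by a crowded monomer, or else carries a factor $L^{-J/2}$. For large $A$, the sum of $(C/A)^{|Y|}$ over connected $Y$ containing a given block is at most $1$. The sum over $X'$ is therefore at most
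$$\exp\big(5^d(|\mathcal M|+|\nu|_{\rm cr})+L^{-J/2}|\Lambda|\ell_J^{-d}\big).$$
The sum over $\mathcal M$ then costs $(1+CL^{-J/2})^{|\nu|}$, and each crowded monomer costs $C\Theta_0^{J+1}$. With (3.1), this proves (i). ∎

*Proof of Theorem 2.2(ii).* We first construct a 1-form $u$ with $\mathrm d^*u=\tilde\rho$.

For a monomer $x\in\Omega$, let $u^x$ be the average over $y\in\Omega$ of the unit flow along the coordinate path from $y$ to $x$. Then $\|u^x\|_1=O(ST^{2/d})$, and the mass of $u^x$ in any cube of side $\ell_J$ is $O(\ell_J)$. By (3.2), $\nabla^l\chi_Ju^x=O(\ell_J^{1-d-l})$ for $l\le2d$.

Let $\bar\rho$ be $\rho$ averaged over each box. The function $\bar\rho/F-F\mathrm d^*a$ is $T$-periodic, has mean zero, and is bounded by $(O(S^{-d})+o(1))T^{-2}$. Summing successively along the coordinate directions, we write it as $\mathrm d^*u'$ with $\|u'\|_\infty\le(O(S^{-d})+o(1))T^{-1}$.

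Set $u=u'+F^{-1}\sum_x\rho_xu^x$. Since $T^{2/d}\ell_J^{1-d}\to0$,
$$(u,\chi_Ju)\le(O(S^{-2d})+o(1))\mathcal V,\qquad\mathcal H_J(X^+;0,\chi_Ju)=o(1)|X|.\tag{7.5}$$

Every term of the sum over $b$ is nonnegative. We keep one term with $\|b-u_0\|\le1$, where $u_0$ is the constant part of $u$. Such a term exists because the spacing in this norm is $F^{-1}|\Lambda|^{1/d-1/2}$. Then $\mathcal E+\|b\|^2\le2(u,\chi_Ju)+2$.

Write $\zeta_J=\mathsf P\chi_Ju+\zeta$. The field in (7.3) becomes $\eta_1+\zeta$, with $\eta_1=Fa'+\chi_Ju+b-u_0$. By (7.2) and (7.5), $G_J(X^+;g,\eta_1)\le C|X|$.

All monomers are isolated, so every admissible connected $X$ has $i(X)\ge1$ and $|X|\le2|X|'+3^d$. Thus (7.4) gives, for each block $B$,
$$\sum_{X\supset B}|\mathsf k(X,\eta_1+\zeta)|e^{|X|}\le C_AL^{-J/2}\Psi_B(\zeta),\qquad\Psi_B(\zeta)=\sum_{X\supset B\text{ connected}}A^{-|X|/3}e^{(1+\epsilon)G_J(X^+;0,\zeta)}.$$
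The function $\Psi_B$ is even and convex, and $\mathbb E\Psi_B(\zeta_J)\le1$ by Lemma 3.1(iii).

Let $\mathcal G$ be the set of $\zeta$ with $\Psi_B(\zeta)\le L^{J/4}$ for all $B$. On $\mathcal G$, (2.1) and (3.1) show that the sum in (7.3) is at least $e^{-o(\mathcal V)}$, for every $\vartheta$. Off $\mathcal G$, the $\vartheta$-integral is nonnegative, by Proposition 4.2 and (5.2).

The Gaussian correlation inequality [Ro] states that symmetric convex sets are positively correlated under a centred Gaussian measure. Together with Markov's inequality, it gives
$$\mathbb P(\zeta_J\in\mathcal G)\ge(1-L^{-J/4})^{|\Lambda|\ell_J^{-d}}=e^{-o(\mathcal V)}.$$
Since $\mathcal G$ is symmetric, the Cameron–Martin formula and Jensen's inequality give
$$\mathbb P(\zeta_J-\mathsf P\chi_Ju\in\mathcal G)\ge e^{-(u,\chi_Ju)/2}\,\mathbb P(\zeta_J\in\mathcal G).$$
With (7.1) and (7.5), this proves (ii). ∎

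## A Proof of Lemma 2.1

Expand $\prod_p\big(1+(e^{\beta\operatorname{Re}\operatorname{tr}U_p}-1)\big)$, and let $\gamma_i$ be the connected components of the set of edges of the selected plaquettes. Expand also in the degree $k_e$ of each $h_e$. Counting the variables $\bar\psi$ at even sites and $\psi$ at odd sites gives the constraint $\nu_x+\sum_{e\ni x}k_e=N$.

On the edges outside the $\gamma_i$ we use the one-link integral of [RW],
$$\int dU_e\,\frac{h_e^k}{k!}\,e^{h_e'}=w(k)(M_xM_y)^k .$$
This is Schur orthogonality for the exterior powers of $\mathbb C^N$. Each site outside the $\gamma_i$ then contributes $\int M_x^N=N!$.

The remaining integral factorises. It gives the stated formula, with
$$y(\gamma,k)=\sum_{\mathcal P}\int\prod_{p\in\mathcal P}\big(e^{\beta\operatorname{Re}\operatorname{tr}U_p}-1\big)\prod_{e\in\gamma}\frac{h_e^{k_e}e^{h_e'}}{k_e!\,w(k_e)}\prod_{x}\frac{M_x^{N-\sum_{e\in\gamma,\,e\ni x}k_e}}{N!}.$$
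Here $\mathcal P$ runs over sets of plaquettes with edge set $\gamma$, and $x$ runs over the vertices of $\gamma$. We set $y=0$ if an exponent is negative. There are at most $C^{|\gamma|}$ sets $\mathcal P$, each with at least $|\gamma|/4$ elements, and the bound follows.

The substitution $U\mapsto\bar U$ shows that $y$ is real. Invariance under automorphisms that preserve parity is clear. If $E$ reverses parity, substitute $\bar\psi_x\mapsto\psi_{Ex}$, $\psi_x\mapsto-\bar\psi_{Ex}$ and $U_e\mapsto U_{Ee}^{\mathsf T}$. This maps $M_x$, $h_e$, $h_e'$ and the plaquette terms to their images under $E$, and it preserves the integral. ∎

## B Proof of Lemma 4.1

By Stirling's formula, for complex $|n|\le N/4d$,
$$\log v(k_0+n)=-\frac{n^2}{2F_0^2}+\mathsf r(n),\qquad|\mathsf r(n)|\le C\Big(\frac{|n|}N+\frac{|n|^3}{N^2}\Big),$$
with $\mathsf r$ holomorphic.

For $x\in[0,1]$, we also have $\log v(Nx)=-NI(x)+O(\log N)$. Here $I$ is $x\log x-(1-x)\log(1-x)$ minus its tangent at $1/2d$. It is strictly convex on $[0,\frac12]$ and concave on $[\frac12,1]$. Moreover
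$$I(1)=\log2d-2+1/d>0\qquad(d\ge3).$$
Hence $v(k)\le Ce^{-c(k-k_0)^2/N}$ at all integers.

Fix a small $c_2(d)$. Let $\mathsf c(n)$ be the convolution of $\max(-c_2N,\min(n,c_2N))$ with the Gaussian density of variance $N$. It is entire. On any strip $|\operatorname{Im}n|=O(\sqrt N)$,
$$|\mathsf c(n)|\le\min(|\operatorname{Re}n|,c_2N)+O(\sqrt N).$$
For real $|n|\le c_2N/2$, we have $|\mathsf c(n)-n|\le e^{-cN}$.

Put $v_1(k_0+n)=\exp(-n^2/2F_0^2+\mathsf r(\mathsf c(n)))$. For $|\operatorname{Im}s|\le h_*$,
$$|e^{\mathsf r(\mathsf c(Fs))}-1|\le C_{h_*}N^{-1/2}(1+|s|^3)e^{(\operatorname{Re}s)^2/8}.$$
At all integers, $|v(k)-v_1(k)|\le e^{-cN-c(k-k_0)^2/N}$.

Let $\iota(n)=e^{-n^2/N}\sin(\pi n)/(\pi n)$. We extend $v$ from the integers by
$$v_1(k)+\sum_{k'\in\mathbb Z}\big(v(k')-v_1(k')\big)\iota(k-k').$$
In the strip, the sum is at most
$$\exp\big(-cN+C_{h_*}\sqrt N-c'(\operatorname{Re}k-k_0)^2/N\big),$$
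with $c'=c'(d)>0$. Since $t$ is small, these two estimates give the bound on $f$ with some $\kappa_1(d)<1$.

Finally, extend $y(\gamma,\cdot)$ by $\sum_{k'}y(\gamma,k')\prod_{e\in\gamma}\iota(k_e-k_e')$. In the strips this is at most $(C_{N,h_*}|\beta|)^{|\gamma|/4}$, which is at most $\epsilon_N^{|\gamma|}$ for small $\beta_0$. ∎
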